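\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{const}[thm]{Construction}
\newtheorem{remark}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}
\newtheorem{ex}[thm]{Example}

\renewcommand{\subset}{\subseteq}
\newcommand{\set}[2]{\left\{ #1 :\, #2 \right\}}
\newcommand{\seqq}[2]{\left\langle #1 :\, #2\right\rangle}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\ext}[2]{#1^\frown(#2)}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\es}{\emptyset}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Tag}{\mathrm{Tag}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}

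\title[Pinned equivalence relations and CLI groups]{Pinned equivalence relations and classification by CLI groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Hjorth, the orbit equivalence relations of CLI Polish groups are pinned. We prove the converse for Borel equivalence relations which are classifiable by countable structures: every pinned such relation is Borel reducible to an orbit equivalence relation of a non-archimedean CLI group. This applies in particular to Shani's relation $E_\Pi$.

The proof has two parts. We show that a pinned relation has complete invariants which are ``definably countable'' of some countable rank $\alpha$. We then construct, for each $\alpha$, a single CLI permutation group which classifies all invariants of that rank. It also follows that if a sentence of $L_{\omega_1\omega}$ has no uncountable model, then isomorphism of its models is classifiable by a CLI group.
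\end{abstract}

\maketitle

\section{Introduction}

For equivalence relations $E$ and $F$ on standard Borel spaces, $E$ is \textbf{Borel reducible} to $F$, written $E\leq_B F$, if some Borel map $f$ satisfies $x\mathrel{E}y\iff f(x)\mathrel{F}f(y)$. Given a Polish group $G$, say that $E$ is \textbf{classifiable by $G$} if it is Borel reducible to the orbit equivalence relation of a continuous action of $G$ on a Polish space. Say that $E$ is \textbf{classifiable by countable structures} if it is Borel reducible to isomorphism of countable structures in some countable language.

A Polish group is \textbf{non-archimedean} if it is isomorphic to a closed group of permutations of a countable set. It is \textbf{CLI} if it has a compatible metric which is complete and left invariant. Locally compact and solvable Polish groups are CLI (see \cite{Gao09}). Countable products of countable Borel equivalence relations are classifiable by CLI groups, and so are their $\Gamma$-jumps \cite{CC22}. Equality of countable sets of reals, $=^+$, is not \cite{Hjo99}.

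\subsection{The pinned obstruction}

Hjorth's proof of the last fact rests on a forcing property. An equivalence relation is \textbf{pinned} if, roughly, every equivalence class in a generic extension which does not depend on the generic filter has a member in the ground model (Definition~\ref{def;pinned}).

\begin{fact}[Hjorth \cite{Hjo99}, see {\cite[Chapter 17]{Kano08}}]\label{fact;hjorth}
An equivalence relation which is classifiable by a CLI group is pinned.
\end{fact}

Pinned relations have since been studied in depth \cite{Kano08,Zap11,LZ20}. Another obstruction to classification by CLI groups, of a dynamical kind, was found by Lupini and Panagiotopoulos \cite{LP18}. The Bernoulli shift of a Polish permutation group is known to be classifiable by a CLI group exactly when that group is itself CLI \cite{KMPZ22}. These results show when a CLI classification is impossible. Our main theorem produces such a classification whenever Fact~\ref{fact;hjorth} allows one.

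\begin{thm}\label{thm;main}
Let $E$ be a Borel equivalence relation which is classifiable by countable structures. The following are equivalent:
\begin{enumerate}
\item $E$ is pinned;
\item $E$ is classifiable by a CLI group;
\item $E$ is classifiable by a non-archimedean CLI group;
\item $E$ is Borel reducible to isomorphism of the countable models of an $L_{\omega_1\omega}$-sentence which has no uncountable model.
\end{enumerate}
\end{thm}

To our knowledge, the implication from (2) to (3) is new as well.

Hjorth \cite{Hjo02} proved that if the orbit equivalence relation of a Polish $G$-space $X$ is Borel, then it is classifiable by countable structures if and only if no turbulent Polish $G$-space has a continuous $G$-embedding into $X$. So the two classical obstructions are together complete.

\begin{cor}
Let $X$ be a Polish $G$-space whose orbit equivalence relation $E$ is Borel. Then $E$ is classifiable by a non-archimedean CLI group if and only if $E$ is pinned and no turbulent Polish $G$-space has a continuous $G$-embedding into $X$.
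\end{cor}

We do not settle whether every pinned Borel orbit equivalence relation, turbulent ones included, is classifiable by a CLI group.

\subsection{Sentences with no uncountable models}

Gao \cite{Gao98} showed that the automorphism group of a countable structure is CLI if and only if its Scott sentence has no uncountable model. We prove a counterpart of this for arbitrary sentences.

\begin{thm}\label{thm;sentence}
If an $L_{\omega_1\omega}$-sentence has no uncountable model, then isomorphism of its countable models is classifiable by a non-archimedean CLI group.
\end{thm}

Here the automorphism groups of the models are of no help. The models may all be rigid, and the classifying group has to be built from scratch.

\subsection{Definably countable invariants}

Shani \cite{Sha19} studied classification by sequences of definably countable sets of reals. His main example is the relation $E_\Pi$. Its invariants are the sequences $\seqq{A_n}{n<\omega}$ of nonempty countable sets of reals in which each member of $A_{n+1}$ computes each member of $A_n$. He showed that $E_\Pi$ is pinned and reducible to $=^+$, but is not reducible to $E_\infty^\omega$ or to any $\Gamma$-jump of the universal countable Borel equivalence relation $E_\infty$. By a theorem of Allison \cite{All20}, it is therefore not classifiable by a non-archimedean group with a two-sided invariant metric. On the other hand:

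\begin{cor}
$E_\Pi$ is classifiable by a non-archimedean CLI group.
\end{cor}

In Definition~\ref{def;rank} we iterate definable countability transfinitely, to get the notion of a class of structures of \textbf{rank at most $\alpha$}. This is a uniform version of Deissler's rank for minimal models \cite{Dei77}. Related ranks for Polish groups are studied in \cite{AP24}. In Section~\ref{sec;rank} we show that the pinned relations in Theorem~\ref{thm;main} have invariants of countable rank. That part adapts ideas of Keisler \cite{Kei70} and of Gregory \cite{Gre73}, who characterized the infinitary theories having uncountable models. The main work is the following theorem, which occupies Sections~\ref{sec;group} and~\ref{sec;class}.

\begin{thm}\label{thm;group}
For each countable ordinal $\alpha\geq 1$ there is a non-archimedean CLI group $G_\alpha$ such that isomorphism on any Borel class of rank at most $\alpha$ is classifiable by $G_\alpha$.
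\end{thm}

\section{Preliminaries}\label{sec;prelim}

\begin{fact}[See \cite{Gao98}]\label{fact;cli}
Let $\Omega$ be countable and $\Lambda\leq\Sym(\Omega)$. Suppose that every map $\Omega\to\Omega$ which is a pointwise limit of members of $\Lambda$ is surjective. Then the closure of $\Lambda$ in $\Sym(\Omega)$ is CLI, and it contains all these limits.
\end{fact}

This holds because a sequence is Cauchy in the usual left invariant metric exactly when it converges pointwise.

We need three standard tools from effective descriptive set theory.

\begin{fact}\label{fact;effective}
\begin{enumerate}
\item Two disjoint $\Sigma^1_1$ sets which are invariant under a $\Sigma^1_1$ equivalence relation are separated by an invariant $\Delta^1_1$ set \cite{HKL90}.
\item The Gandy--Harrington topology, generated by the $\Sigma^1_1$ sets, satisfies the Baire category theorem \cite{HKL90}.
\item The least fixed point of a monotone $\Pi^1_1$ operator on subsets of $\omega$ is $\Pi^1_1$ \cite{Spe61}.
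\end{enumerate}
\end{fact}

\begin{defn}[See \cite{Kano08}]\label{def;pinned}
An analytic equivalence relation $E$ on $X$ is \textbf{pinned} if the following holds. Whenever $Q$ is a poset and $\tau$ is a $Q$-name for a member of $X$ such that $Q\times Q$ forces the left and right copies of $\tau$ to be $E$-equivalent, there is $x\in X$ such that $Q$ forces $\tau\mathrel{E}\check{x}$.
\end{defn}

For a countable relational language $L$, let $\Mod(L)$ be the space of $L$-structures with universe $\omega$. A \textbf{class} is an isomorphism invariant subset of $\Mod(L)$. A structure $N$, of any cardinality, is a \textbf{virtual member} of an analytic class $\KK$ if in some generic extension $N$ is isomorphic to a member of $\KK$. By Shoenfield absoluteness this does not depend on the code chosen for $\KK$.

\begin{lem}\label{lem;rigid}
Let $E$ be a pinned Borel equivalence relation which is classifiable by countable structures. Then there is a Borel reduction $x\mapsto M_x$ of $E$ to isomorphism, with values in an analytic class which has no uncountable virtual member.
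\end{lem}
\begin{proof}
We first make the invariants rigid, by the usual Scott analysis (compare \cite{Fri00}). Let $f$ be a Borel reduction of $E$ to isomorphism. For tuples of equal length in two structures, write $\bar a\equiv_\beta\bar b$ if they have the same atomic type and, for each $\beta'<\beta$, every one point extension of either tuple is $\equiv_{\beta'}$-related to a one point extension of the other. The pairs $(f(x),f(y))$ with $x,y$ inequivalent form an analytic set of non-isomorphic pairs. By boundedness there is $\gamma<\omega_1$ such that $f(x)\not\equiv_\gamma f(y)$ for all these pairs.

The elements of $M_x$ are the pairs $(\beta,[\bar a]_{\equiv_\beta})$, where $\beta\leq\gamma$ and $\bar a$ is a tuple in $f(x)$. Unary predicates record $\beta$, the length of $\bar a$, and the atomic formulas true of $\bar a$. A binary relation joins $(\beta,[\bar a])$ to $(\beta',[\bar a b])$ for all $b$ and all $\beta'<\beta$. We can transfer $M_x$ to $\omega$ in a Borel way. By induction on $\beta$, an isomorphism $M_x\to M_y$ can send $(\beta,[\bar a])$ to $(\beta,[\bar b])$ only if $\bar a\equiv_\beta\bar b$. So each $M_x$ is rigid and $x\mapsto M_x$ is a reduction. Both properties persist in generic extensions.

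Let $\KK$ be the class of copies of the structures $M_x$, and let $N$ be a virtual member. Choose $Q$ and $\tau$ so that $Q$ forces $M_\tau\cong N$. The two copies of $\tau$ are forced to be $E$-equivalent. So there is $x$ in the ground model such that $Q$ forces $M_x\cong N$. By rigidity, two mutually generic extensions contain the same isomorphism $M_x\to N$. It then lies in the ground model, so $N$ is countable.
\end{proof}

\subsection{Notation}
An \textbf{$n$-ary family} on a class $\CC$ is an isomorphism invariant set $P\subset\CC\times\omega^n\times\omega$. Its \textbf{sections} are the sets $P^M(\bar a)=\set{b}{(M,\bar a,b)\in P}$, for $M\in\CC$ and $\bar a\in\omega^n$. We write $\#S$ for the size of a finite set $S$, $\es$ for the empty sequence, and $\gen{C}$ for the subalgebra generated by a subset $C$ of an algebra.

\section{Definably countable classes of structures}\label{sec;rank}

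\begin{defn}\label{def;rank}
Let $P$ be a Borel $n$-ary family on a Borel class $\CC$. Say that $P$ has \textbf{rank at most $0$} if each section has at most one element. For $0<\beta<\omega_1$, say that $P$ has \textbf{rank at most $\beta$} if there are
\begin{itemize}
\item a Borel $n$-ary family $P^*$, all of whose sections are nonempty, and
\item Borel $(n+1)$-ary families $P_j$ for $j\in\beta\times\omega$, with $P_{(\gamma,i)}$ of rank at most $\gamma$,
\end{itemize}
such that for all $M$ and $\bar a$,
\begin{equation}\label{eq;rank}
P^M(\bar a)=\bigcup_j P_j^M(\bar a,c)\qquad\textrm{for every }c\in (P^*)^M(\bar a).
\end{equation}
We call such an element $c$ a \textbf{witness}. The class $\CC$ has rank at most $\alpha$ if the $0$-ary family whose section at $M$ is all of $M$ does. It is \textbf{definably countable} if this holds for some $\alpha<\omega_1$.
\end{defn}

By induction, a bound on the rank is preserved when we pass to a Borel subfamily, restrict to a Borel subclass, or insert dummy parameters. So if $\CC$ has rank at most $\alpha$, then every Borel family on $\CC$ does. Using a dummy witness, we also see that a countable union of families of rank below $\beta$ has rank at most $\beta$.

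\begin{ex}
View an invariant $\seqq{A_n}{n<\omega}$ of $E_\Pi$ as a structure on the disjoint union of the sets $A_n$, with unary predicates for these sets and for the digits of the reals. Then $A_n$ has rank at most $1$. The witnesses are the reals $c\in A_{n+1}$, and the $i$-th piece holds the member of $A_n$, if any, which the $i$-th program computes from $c$. So this class has rank at most $2$.
\end{ex}

\begin{thm}\label{thm;rank}
An analytic class with no uncountable virtual member is contained in a definably countable Borel class.
\end{thm}

Before the proof, we deduce the main results from this and Theorem~\ref{thm;group}.

\begin{proof}[Proof of Theorems~\ref{thm;sentence} and~\ref{thm;main}]
Satisfaction is absolute, so a virtual member of the class of models of a sentence is a model of that sentence. Theorem~\ref{thm;sentence} therefore follows from Theorems~\ref{thm;rank} and~\ref{thm;group}. It gives (4)$\implies$(3) in Theorem~\ref{thm;main}. Clearly (3)$\implies$(2), and (2)$\implies$(1) is Fact~\ref{fact;hjorth}.

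Assume (1). By Lemma~\ref{lem;rigid} and Theorem~\ref{thm;rank}, $E$ reduces to isomorphism on a definably countable class $\CC$. Only countably many families are used in verifying the rank of $\CC$. By the L\'opez-Escobar theorem they are defined by $L_{\omega_1\omega}$-formulas. Take the sentence which says that these formulas satisfy the conditions of Definition~\ref{def;rank}. It is true throughout $\CC$. In any model of it, induction on the rank using \eqref{eq;rank} shows that the universe is countable. This proves (4).
\end{proof}

We turn to Theorem~\ref{thm;rank}. Fix a nonempty analytic class $\KK$ and a continuous map $\theta\colon\omega^\omega\to\Mod(L)$ with range $\KK$. After relativizing, we may assume that $L$ and $\theta$ are recursive.

Let $\Sc$ be the least collection of $\Delta^1_1$ families on $\Mod(L)$ which contains an $n$-ary $\Delta^1_1$ family $P$ whenever either
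\begin{itemize}
\item all sections of $P$ have at most one element, or
\item there is an $n$-ary $\Delta^1_1$ family $R$ with nonempty sections such that every triple $(M,\bar a c,b)$ with $c\in R^M(\bar a)$ and $b\in P^M(\bar a)$ lies in a member of $\Sc$.
\end{itemize}
There are only countably many $\Delta^1_1$ families, so by induction each member of $\Sc$ has countable rank. In terms of the usual $\Pi^1_1$ set of codes for $\Delta^1_1$ sets, the two clauses define a monotone $\Pi^1_1$ operator. Hence the set of codes for members of $\Sc$ is $\Pi^1_1$, and so is the union $C_n$ of the $n$-ary members of $\Sc$. Define the $\Sigma^1_1$ families
\[
F_n=(\KK\times\omega^n\times\omega)\setminus C_n .
\]

If $F_0$ is empty, then $\KK$ is contained in the Borel class $\set{M}{C_0^M=\omega}$, which is definably countable. So assume that $F_0$ is not empty. We will find an uncountable virtual member of $\KK$.

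\begin{lem}\label{lem;generic}
There is $M\in\KK$ such that $F_0^M\neq\es$ and, for every $n$-ary $\Sigma^1_1$ family $D$ and all $\bar a$ and $c$,
\[
D^M(\bar a)\cap F_n^M(\bar a)\neq\es\implies D^M(\bar a)\cap F^M_{n+1}(\bar a,c)\neq\es .
\]
\end{lem}
\begin{proof}
Fix $D$, $\bar a$ and $c$. We may assume that $D\subset F_n$. The premise and the conclusion define $\Sigma^1_1$ sets of structures, $U$ and $U'$. We show that every nonempty $\Sigma^1_1$ set $W\subset U$ meets $U'$. The implication then holds on a dense open set in the Gandy--Harrington topology, and the lemma follows from the Baire category theorem.

Suppose that $W$ misses $U'$. Let $R$ be the closure of $W\times\{(\bar a,c)\}$ under isomorphism. Then $R$ is contained in the invariant $\Pi^1_1$ set
\[
\set{(M,\bar e,c')}{D^M(\bar e)\subset C_{n+1}^M(\bar e,c')}.
\]
Choose a $\Delta^1_1$ family $R_1$ between the two. The $\Sigma^1_1$ family of all $(M,\bar e,b)\in D$ with $R^M(\bar e)\neq\es$ is nonempty. It is contained in the invariant $\Pi^1_1$ set
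\[
\set{(M,\bar e,b)}{R_1^M(\bar e)\neq\es\textrm{ and }b\in C_{n+1}^M(\bar e,c')\textrm{ for all }c'\in R_1^M(\bar e)}.
\]
Choose a $\Delta^1_1$ family $P$ between these two. Once its empty sections are replaced by $\omega$, the family $R_1$ shows that $P\in\Sc$. But $P$ meets $F_n$, a contradiction.
\end{proof}

Expand this structure $M$ by the relations $F_n$ and by relations $H_{u,n}$, for $u\in\omega^{<\omega}$ and $n<\omega$. Here $H_{u,n}(a_0,\dots,a_{n-1})$ says that for some $z$ extending $u$ there is an isomorphism $\theta(z)\to M$ which sends each $i<n$ to $a_i$.

Call a formula \textbf{primitive} if it is built from atomic formulas by finite conjunctions and existential quantifiers. Primitive formulas in the expanded language define invariant $\Sigma^1_1$ sets. So $M$ satisfies the following countable theory $\Theta$, where free variables are universally quantified.
\begin{enumerate}
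\item[(a)] $\exists y\,F_0(y)$, and $F_n(\bar x,y)\to y\neq x_i$.
\item[(b)] $F_n(\bar x,y)\wedge p(\bar x,y)\to\exists y'\,(F_{n+1}(\bar x,x',y')\wedge p(\bar x,y'))$, for primitive $p$.
\item[(c)] $H_{\es,0}$. Also, if $H_{u,n}(\bar x)$, then for every $y$ there are proper extensions $u'$ of $u$ and $\bar x'$ of $\bar x$ such that $y$ occurs in $\bar x'$ and $H_{u',n'}(\bar x')$, where $n'$ is the length of $\bar x'$.
\item[(d)] $H_{u,n}(\bar x)\to\chi(\bar x)$, whenever $\chi$ is an atomic or negated atomic $L$-formula which is true of $(0,\dots,n-1)$ in $\theta(z)$ for all $z$ extending $u$.
\end{enumerate}
Each axiom can be written as $\forall\bar x\,(p(\bar x)\to\bigvee_i q_i(\bar x))$. Here $p$ is a finite conjunction of atomic formulas, each $q_i$ is primitive, and the disjunction is countable and may be empty. In particular $\Theta$ is preserved under unions of chains.

\begin{lem}\label{lem;extension}
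Every countable model $N$ of $\Theta$ is a proper substructure of a countable model of $\Theta$.
\end{lem}
\begin{proof}
Enumerate $N$ as $a_0,a_1,\dots$ and take variables $y_0,y_1,\dots$. We construct increasing finite sets $\Delta_n$ of atomic formulas with parameters among $a_0,\dots,a_{n-1}$. We also construct assignments $f_n$ of the variables in $N$ which satisfy $\Delta_n$ and $F_n(a_0,\dots,a_{n-1},y_0)$. By (a) we can start with $\Delta_0=\es$.

At stage $n$ we consider one axiom and one tuple made of variables and of parameters $a_i$ with $i<n$. Each such pair is considered infinitely often. Suppose the premise of the axiom holds of the tuple under $f_n$. Then so does some disjunct $q_i$, and we add its atomic conjuncts to $\Delta_n$, with fresh variables in place of the quantified ones. Otherwise we add nothing. This defines $\Delta_{n+1}$. To obtain $f_{n+1}$, apply (b) to the conjunction of $\Delta_{n+1}$, with all variables but $y_0$ existentially quantified.

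In the reduced power of $N$ modulo the cofinite filter, let $N'$ be the substructure formed by the constant sequences and the sequences $\seqq{f_n(y_k)}{n<\omega}$. If the premise of an axiom holds of a tuple in $N'$, then it holds under $f_n$ for all large $n$. So a disjunct of the conclusion was added at some stage, and it holds in $N'$. Thus $N'\models\Theta$. Finally $f_n(y_0)\neq a_i$ for $n>i$, by (a), so $N'\neq N$.
\end{proof}

A chain of length $\omega_1$ now gives an uncountable model $N$ of $\Theta$. Pass to a generic extension in which $N$ is countable. Applying (c) repeatedly, we get $z\in\omega^\omega$ and an enumeration of $N$. By (d) and the continuity of $\theta$, this enumeration is an isomorphism from $\theta(z)$ to the $L$-reduct of $N$. So this reduct is an uncountable virtual member of $\KK$, and Theorem~\ref{thm;rank} is proved.

\section{A CLI group for each countable ordinal}\label{sec;group}

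Fix $1\leq\alpha<\omega_1$. The group $G_\alpha$ acts on formal names for elements of a structure. An element is named by intersecting finitely many of the sets met while descending through \eqref{eq;rank}. The witnesses used in the descent need names of their own, so we work with a tree of copies of one algebra of names.

When a witness is changed, the names which mention it move. We must prevent a convergent sequence of such changes from carrying a name off to infinity. To do so we require small group elements to preserve certain well-founded systems of subalgebras, called flags. In Section~\ref{sec;class} we show that this leaves enough group elements.

\subsection{An algebra of names}

Make $\omega_\bot=\omega\cup\{\bot\}$ into an algebra with the constant $\bot$ and two ternary operations:
\begin{itemize}
\item $t(x,a,b)$ is the image of $x$ under the permutation which exchanges $a$ and $b$ and fixes everything else;
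\item $t'(x,a,b)$ is $t(x,a,b)$ if $a,b\neq\bot$, and is $x$ otherwise.
\end{itemize}
Both operations are involutions in $x$, and every subset containing $\bot$ is a subalgebra.

``Free algebra'' will refer to the variety generated by $\omega_\bot$. The value of a term is $\bot$ or one of its arguments, and the choice depends only on the equalities among the arguments and $\bot$. So finitely generated free algebras are finite. Our free algebras have a distinguished generator $o$. Call an element \textbf{proper} if no homomorphism to $\omega_\bot$ which sends $o$ into $\omega$ sends that element to $\bot$. This is not affected by adding generators.

Let $J=\alpha\times\omega$, with $\rk(\beta,i)=\beta$. Write $J$ as an increasing union of finite sets $J_n$. A \textbf{tag} is a finite sequence
\[
s=((d_0,j_0),\dots,(d_{k-1},j_{k-1})),
\]
where the $d_i$ are proper elements, $j_i\in J$, and $\rk(j_0)>\dots>\rk(j_{k-1})$. Put $\rk(s)=\rk(j_{k-1})$ and $\rk(\es)=\alpha$. A \textbf{leaf} is a tag of rank $0$. A \textbf{state} is a pair $(S,m)$, where $m<\omega$ and $S$ is a finite set of tags which is closed under initial segments and contains a leaf.

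\begin{const}
We define finite sets $B_0\subset B_1\subset\cdots$ and free algebras $T_0\subset T_1\subset\cdots$ on them. Let $B_0=\{o\}$. Given $T_n$, let $\Tag_n$ be the finite set of tags with all $d_i\in T_n$ and all $j_i\in J_n$. Let $B_{n+1}$ consist of $o$ and the states $(S,m)$ with $S\subset\Tag_n$ and $m\leq n$.

Then $T=\bigcup_nT_n$ is free on $B=\bigcup_nB_n$. Let $Z$ be the set of proper elements of $T$. From now on tags are formed from members of $Z$. Thus $B$ consists of $o$ and all the states.
\end{const}

By an \textbf{automorphism} of $T$ we always mean one which maps $Z$ onto $Z$. This is automatic if $o$ is fixed. Let $\Fin$ be the countable group of automorphisms which fix all but finitely many members of $B$. We identify a permutation of $B$ fixing $o$ with the automorphism it induces. Such permutations normalize $\Fin$.

\subsection{The group}

A \textbf{node} is a finite sequence of tags, none of which is a leaf. We write $\nu s$ for the node obtained by appending the tag $s$ to $\nu$ as one entry. A \textbf{point} is a pair $(\nu,v)$, where $\nu$ is a node and $v\in T$.

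Let $g=(g_\nu)$ be a family of automorphisms of $T$ indexed by the nodes. It determines a permutation $\hat g_\nu$ of the tags for each $\nu$, and permutations of the nodes and of the points. These fix the empty tag and the empty node, and satisfy
\[
\hat g_\nu(\ext{s}{d,j})=\ext{\hat g_\nu(s)}{g_{\nu s}d,\,j},\qquad
g(\nu s)=(g\nu)\,\hat g_\nu(s),\qquad
g(\nu,v)=(g\nu,g_\nu v).
\]
Let $\tilde g_\nu$ be the permutation of $B$ which fixes $o$ and sends $(S,m)$ to $(\hat g_\nu S,m)$. Note that $\hat g_\nu$ and $\tilde g_\nu$ depend only on the automorphisms $g_{\nu s}$ at the children of $\nu$. These families form a group of permutations of the points, in which
\[
(fg)_\nu=f_{g\nu}\,g_\nu\qquad\textrm{and}\qquad\widetilde{(fg)}_\nu=\tilde f_{g\nu}\,\tilde g_\nu .
\]

\begin{defn}
$\Lambda$ is the subgroup of those $g$ such that $g_\nu$ is the identity for all but finitely many $\nu$, and $g_\nu\in\Fin\cdot\tilde g_\nu$ for every $\nu$.
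\end{defn}

Call an automorphism of $T$ \textbf{regular} if it maps $T_n$ onto $T_n$ for all large $n$. Members of $\Fin$ are regular, since each $T_n$ is finite.

\begin{lem}\label{lem;regular}
Suppose that the automorphisms $g_{\nu s}$ at the children of $\nu$ are regular, and that all but finitely many of them are the identity. Then $\tilde g_\nu B_n=B_n$ for all large $n$, and every member of $\Fin\cdot\tilde g_\nu$ is regular. For $g\in\Lambda$ this applies at every node.
\end{lem}
\begin{proof}
For all large $n$, every $g_{\nu s}$ preserves $T_n$. Then $\hat g_\nu$ preserves $\Tag_n$ and $\tilde g_\nu$ preserves $B_{n+1}$. For the last statement, go through the finitely many nodes at which $g_\nu$ is not the identity, in order of decreasing length.
\end{proof}

\begin{remark}\label{rem;path}
Suppose that $g_\nu$ is the identity unless $\nu$ is an initial segment of a fixed node $\mu$. Then $\tilde g_\nu$ is the identity unless $\nu$ is a proper initial segment of $\mu$. Moreover $g$ fixes each initial segment $\nu s$ of $\mu$, because $\hat g_\nu(s)$ depends only on the maps $g_{\nu s'}$ with $s'$ a proper initial segment of $s$. In particular, any $\rho\in\Fin$ is $g_\mu$ for some $g\in\Lambda$ of this kind: put $g_\nu=\tilde g_\nu$ at the proper initial segments of $\mu$, starting with the longest.
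\end{remark}

For a tag $s$, let $B(s)$ be the set of states $(S,m)$ with $s\in S$. For $k,n<\omega$ put
\[
B_{k,n}(s)=\set{(S,m)\in B(s)}{\#S<k,\textrm{ or }\#S=k\textrm{ and }(S,m)\in B_n}.
\]
If $s$ is not a leaf and $d\in Z$, put $B(s,d)=\bigcup_jB(\ext{s}{d,j})$. Here and below $j$ ranges over the members of $J$ with $\rk(j)<\rk(s)$.

\begin{defn}\label{def;flag}
There are three kinds of \textbf{positions} $p$. To each we attach a countable indexed list $(C^p_i)_i$ of subsets of $B$.
\begin{enumerate}
\item $p$ is a leaf $s$. The list consists of $B(s)$ and the sets $B_{k,n}(s)$.
\item $p$ is a pair $(s,d)$, where $s$ is not a leaf and $d\in Z$. The list consists of $B(s)$, the sets $B(\ext{s}{d,j})$, and the sets $B(s,d)\cup B_{k,n}(s)$.
\item $p$ is the symbol $\infty$. The list consists of the sets $B\setminus B_n$.
\end{enumerate}
The \textbf{flag} $\sigma^p$ is the list of subalgebras $(\gen{C^p_i})_i$.
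\end{defn}

The group $\Lambda$ acts on triples $(\nu,p,\sigma)$, where $\sigma$ is a list of subalgebras, by
\[
g(\nu,p,\sigma)=(g\nu,p',g_\nu\sigma).
\]
Here $p'$ is $\hat g_\nu s$, $(\hat g_\nu s,g_{\nu s}d)$ or $\infty$, in the three cases respectively.

\begin{lem}\label{lem;flags}
Let $O$ be the $\Lambda$-orbit of a triple $(\nu_0,p_0,\sigma^{p_0})$, and let $(\nu,p,\sigma)\in O$.
\begin{enumerate}
\item There are $\rho\in\Fin$, $l<\omega$ and sets $C'_i\subset B$ such that $\sigma=(\rho\gen{C'_i})_i$, and $C'_i\setminus B_l=C^p_i\setminus B_l$ for all $i$.
\item $\set{\sigma'}{(\nu,p,\sigma')\in O}=\Fin\cdot\sigma$. In particular $O$ is countable.
\end{enumerate}
\end{lem}
\begin{proof}
Let $(\nu,p,\sigma)=g(\nu_0,p_0,\sigma^{p_0})$. Write $g_{\nu_0}=\rho\pi$, with $\rho\in\Fin$ and $\pi=\tilde g_{\nu_0}$. Choose $l$ such that $\pi B_n=B_n$ for all $n\geq l$. The permutation $\pi$ sends $B(s)$ to $B(\hat g_{\nu_0}s)$ and preserves $\#S$. Outside $B_l$ it also preserves membership in every $B_n$. So (1) holds with $C'_i=\pi C_i^{p_0}$.

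Since $g_{\nu_0}$ normalizes $\Fin$, it is enough to prove (2) for the triple $(\nu_0,p_0,\sigma^{p_0})$. One inclusion follows from Remark~\ref{rem;path}. For the other, suppose that $(\nu,p)=(\nu_0,p_0)$ above. Let $\pi'$ be the identity on $B_l$ and agree with $\pi$ elsewhere. Then $\pi'$ fixes $\sigma^{p_0}$, and $g_{\nu_0}\in\Fin\cdot\pi'$.
\end{proof}

\begin{defn}
Let $\Omega$ be the countable set consisting of the points and of the $\Lambda$-translates of all the triples $(\nu,p,\sigma^p)$. Let $G_\alpha$ be the closure of $\Lambda$ in $\Sym(\Omega)$.
\end{defn}

\begin{prop}\label{prop;cli}
Every pointwise limit $\iota\colon\Omega\to\Omega$ of members of $\Lambda$ is surjective. Hence $G_\alpha$ is CLI.
\end{prop}
\begin{proof}
Let $g^r\in\Lambda$, $r<\omega$, converge pointwise to $\iota$. Fix a node $\nu$. The automorphisms $g^r_\nu$ converge pointwise to an injective homomorphism $\iota_\nu\colon T\to T$. For each position $p$, the list $g^r_\nu\sigma^p$ is eventually constant.

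Say that a subalgebra $A$ is \textbf{covered} if $g^r_\nu A=\iota_\nu A$ for all large $r$.

\begin{claim}\label{claim;covered}
If $A$ is generated by a finite set together with some covered members of a single flag $\sigma^p$, then $A$ is covered.
\end{claim}
\begin{proof}
Take $r$ so large that $g^r_\nu\sigma^p$ has reached its final value and $g^r_\nu$ agrees with $\iota_\nu$ on the finite set. Then $g^r_\nu A'=\iota_\nu A'$ for all covered members $A'$ of $\sigma^p$ at once. So $g^r_\nu A$ and $\iota_\nu A$ have a common generating set.
\end{proof}

We show by induction on $\rk(s)$ that $\gen{B(s)}$ is covered. Suppose that $s$ is not a leaf, and use the flag at the position $(s,o)$. The subalgebras $\gen{B(\ext{s}{o,j})}$ are covered, by the induction hypothesis. The set $B(s,o)\cup B_{k,n}(s)$ is the union of
\begin{itemize}
\item the sets $B(\ext{s}{o,j})$,
\item the sets $B(s,o)\cup B_{k',n'}(s)$ with $k'<k$, and
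\item a finite set.
\end{itemize}
By the claim and induction on $k$, all these sets generate covered subalgebras. Their union is $B(s)$, so the claim applies to $\gen{B(s)}$ as well. If $s$ is a leaf, argue in the same way with the flag at $s$ and the sets $B_{k,n}(s)$.

Now $T$ is generated by $B(\es)$ and $o$, so it is covered. This means that $\iota_\nu$ is surjective. It also preserves $Z$ and its complement. So $(\iota_\nu)$ is a family of automorphisms. The permutations which it induces on the points and on the pairs $(\nu,p)$ are the pointwise limits of those induced by the $g^r$. In particular, every point is in the range of $\iota$.

It remains to treat the triples. Suppose that $\iota(\nu,p,\sigma)=(\nu',p',\sigma')$. For $v\in T$ and large $r$, we have $v\in\sigma_i$ if and only if $\iota_\nu v=g^r_\nu v\in\sigma'_i$. As $\iota_\nu$ is surjective, $\sigma'=\iota_\nu\sigma$.

Apply this to the flag $\sigma^\infty$. For large $r$, the automorphism $(g^r_\nu)^{-1}\iota_\nu$ preserves every $\gen{B\setminus B_n}$. An automorphism lies in $\Fin$ exactly when it fixes one of these subalgebras pointwise. So $(g^r_\nu)^{-1}\iota_\nu$ normalizes $\Fin$, and therefore so does $\iota_\nu$.

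Finally, let $O$ be an orbit of triples and let $(\nu',p')$ occur in it. Let $(\nu,p)$ be the pair which $\iota$ sends to $(\nu',p')$. It also occurs in $O$, because $g^r$ sends it to $(\nu',p')$ for large $r$. By Lemma~\ref{lem;flags}, the lists lying over each of these two pairs form a single $\Fin$-orbit. The map $\iota_\nu$ sends the first orbit into the second, and it normalizes $\Fin$. So it maps the first onto the second.
\end{proof}

\section{Classification by the group $G_\alpha$}\label{sec;class}

Fix a Borel class $\CC\subset\Mod(L)$ of rank at most $\alpha$. For each $0<\beta\leq\alpha$ and each Borel family $P$ of rank at most $\beta$, fix $P^*$ and the families $P_j$ as in Definition~\ref{def;rank}.

To every node $\nu$ and tag $s$ we attach a family $P_{\nu,s}$ of rank at most $\rk(s)$, and a finite sequence of points $\mathrm{h}(\nu,s)$, called the \textbf{history}. The sections of $P_{\es,\es}$ are the whole universe, and $\mathrm{h}(\es,\es)$ is empty. If $s$ is not a leaf, we use $\beta=\rk(s)$ and put
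\begin{align*}
P_{\nu s,\es}&=(P_{\nu,s})^*, & \mathrm{h}(\nu s,\es)&=\mathrm{h}(\nu,s),\\
P_{\nu,\ext{s}{d,j}}&=(P_{\nu,s})_j, & \mathrm{h}(\nu,\ext{s}{d,j})&=\ext{\mathrm{h}(\nu,s)}{\nu s,d}.
\end{align*}
The first line is legitimate because every Borel family on $\CC$ has rank at most $\alpha$.

The length of $\mathrm{h}(\nu,s)$ is the arity of $P_{\nu,s}$. The family $P_{\nu,s}$ does not depend on which members of $Z$ occur in $\nu$ and $s$. Hence for $g\in\Lambda$,
\begin{equation}\label{eq;equivariant}
P_{g\nu,\hat g_\nu s}=P_{\nu,s}\qquad\textrm{and}\qquad \mathrm{h}(g\nu,\hat g_\nu s)=g(\mathrm{h}(\nu,s)).
\end{equation}

\begin{defn}\label{def;valuation}
Let $M\in\CC$. Let $\varphi=(\varphi_\nu)$ be a family of homomorphisms $T\to\omega_\bot$ with $\varphi_\nu(o)\neq\bot$, viewed as a function on the points. Put
\[
D^\varphi_{\nu,s}=P_{\nu,s}^M(\varphi(\mathrm{h}(\nu,s))).
\]
Say that $\varphi$ is a \textbf{valuation} in $M$ if for every node $\nu$,
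\begin{enumerate}
\item $\varphi_\nu(o)\in D^\varphi_{\nu,\es}$;
\item for every state $(S,m)$, $\varphi_\nu(S,m)$ is the unique element of $\bigcap_{s\in S}D^\varphi_{\nu,s}$, or is $\bot$ if this set is empty.
\end{enumerate}
\end{defn}

The intersection has at most one element because $S$ contains a leaf. For a valuation, $\varphi_\nu$ takes values in $D^\varphi_{\nu,\es}\cup\{\bot\}$, so it maps $Z$ into $D^\varphi_{\nu,\es}$. In particular, $\varphi_{\nu s}(d)$ is a witness for every $d\in Z$. So \eqref{eq;rank} gives
\begin{equation}\label{eq;cover}
D^\varphi_{\nu,s}=\bigcup_j D^\varphi_{\nu,\ext{s}{d,j}}\qquad\textrm{for every non-leaf $s$ and every }d\in Z.
\end{equation}
Ranks decrease along tags. So for each $a\in D^\varphi_{\nu,\es}$ there is a leaf all of whose initial segments $s$ satisfy $a\in D^\varphi_{\nu,s}$. Thus $a$ is the $\varphi_\nu$-value of a state. In particular $\varphi_\es$ is surjective.

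To construct valuations we put a weight on the points. Let $|v|$ be the least $n$ with $v\in T_n$, and let $|j|$ be the least $n$ with $j\in J_n$. Put
\begin{gather*}
w(s)=\sum_{(d,j)\textrm{ in }s}\bigl(e(\max\{|d|,|j|\})+2\bigr),\qquad
w(\nu)=\sum_{s\textrm{ in }\nu}(w(s)+1),\\
w(\nu,v)=w(\nu)+e(|v|).
\end{gather*}
Here $e\colon\omega\to\omega$ is strictly increasing, $e(0)=0$, and $e(n+1)$ is chosen recursively to exceed $w(s)$ for all $s\in\Tag_n$. The following properties are immediate.
\begin{enumerate}
\item[(W1)] There are finitely many points of each weight, and $w(\nu,o)=w(\nu)$.
\item[(W2)] The points in $\mathrm{h}(\nu,s)$ have weight less than $w(\nu)+w(s)$.
\item[(W3)] If $b=(S,m)$ is a state and $s\in S$, then $w(\nu)+w(s)<w(\nu,b)$.
\end{enumerate}
So $D^\varphi_{\nu,\es}$ is determined by the values of $\varphi$ at points of weight below $w(\nu)$. Likewise the value at a state is determined by values at points of smaller weight. A valuation can therefore be built by recursion on the weight, and the only freedom is the choice of each $\varphi_\nu(o)$ in the nonempty set $D^\varphi_{\nu,\es}$. Always choosing the least element gives a valuation $\varphi^M$ which is a Borel function of $M$.

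\begin{prop}\label{prop;transitive}
If $\varphi$ and $\varphi'$ are valuations in $M$, then $\varphi'=\varphi\circ g$ for some $g\in G_\alpha$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm;group}]
By Proposition~\ref{prop;cli}, $G_\alpha$ is a non-archimedean CLI group. It preserves $\{\es\}\times T$, so it acts continuously on the Polish space of $(L\cup\{\approx\})$-structures with universe $T$. Given a valuation $\varphi$ in $M$, let $M[\varphi]$ be the following structure on $T$. Its $L$-relations are the preimages under $\varphi_\es$ of those of $M$, and $v\approx v'$ holds when $\varphi_\es(v)=\varphi_\es(v')\neq\bot$.

We check that the Borel map $M\mapsto M[\varphi^M]$ is a reduction. The quotient of the field of $\approx$ by $\approx$ is a copy of $M$. So structures with images in one orbit are isomorphic. Conversely, let $f\colon M\to M'$ be an isomorphism, extended by $f(\bot)=\bot$. Then $f\circ\varphi^M$ is a valuation in $M'$, and $M'[f\circ\varphi^M]=M[\varphi^M]$. By Proposition~\ref{prop;transitive}, this structure lies in the orbit of $M'[\varphi^{M'}]$.
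\end{proof}

The proposition rests on the next lemma. It says that the free choice at a node of large weight can be changed by a small element of the group.

\begin{lem}\label{lem;move}
For every finite $\Omega'\subset\Omega$ there is $N$, equal to $0$ if $\Omega'$ is empty, with the following property. Let $\varphi$ be a valuation in $M$, let $\mu$ be a node with $w(\mu)\geq N$, and let $a\in D^\varphi_{\mu,\es}$. Then there is $g\in\Lambda$ such that
\begin{enumerate}
\item $\psi=\varphi\circ g$ is a valuation in $M$;
\item $\psi_\mu(o)=a$, and $\psi_\nu(o)=\varphi_\nu(o)$ for all $\nu\neq\mu$ with $w(\nu)\leq w(\mu)$;
\item $g$ fixes $\Omega'$ pointwise.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop;transitive}]
List the nodes as $\mu_0,\mu_1,\dots$ in order of nondecreasing weight. Choose finite sets $\Omega_0\subset\Omega_1\subset\cdots$ with union $\Omega$, growing so slowly that the lemma applies to $\Omega_i$ and $\mu_i$.

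Recursively choose $f_i\in\Lambda$, fixing $\Omega_i$ pointwise, such that $\varphi\circ f_0\cdots f_i$ is a valuation which agrees with $\varphi'$ at $(\mu_0,o),\dots,(\mu_i,o)$. The lemma allows this. Indeed, the valuation from the previous step agrees with $\varphi'$ at all points of weight below $w(\mu_i)$, so the two define the same set $D_{\mu_i,\es}$.

The products $f_0\cdots f_i$ converge pointwise on $\Omega$. By Proposition~\ref{prop;cli} their limit $g$ lies in $G_\alpha$, and $\varphi\circ g=\varphi'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem;move}]
Call $(\nu,p)$ \textbf{relevant} if $\Omega'$ contains a triple $(\nu,p,\sigma)$. For each triple in $\Omega'$ fix $\rho$ and $(C'_i)_i$ as in Lemma~\ref{lem;flags}(1). Take one $l$ which works for all of them, so large that each $\rho$ preserves $T_l$ and fixes $B\setminus B_l$ pointwise. Let $N$ exceed
\begin{itemize}
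\item the weights of the points in $\Omega'$;
\item $w(\nu)+e(l)$, for each relevant $(\nu,p)$;
\item $w(\nu)+w(s)$, for each relevant $(\nu,s)$;
\item $w(\nu s,d)$, for each relevant $(\nu,(s,d))$.
\end{itemize}

Let $\varphi$, $\mu$ and $a$ be given. We let $g_\nu$ be the identity unless $\nu$ is an initial segment of $\mu$. We define the remaining $g_\nu$ starting with the longest node. At each step we keep $g_\nu\in\Fin\cdot\tilde g_\nu$, and
\begin{equation}\label{eq;light}
g_\nu v=v\qquad\textrm{whenever }w(\nu,v)<w(\mu).
\end{equation}

\medskip\noindent\textbf{The node $\mu$.}
Choose states $r$ and $r'$ with $\varphi_\mu(r)=\varphi_\mu(o)$ and $\varphi_\mu(r')=a$. Let $g_\mu$ send $o$ to the proper element $t'(o,r,r')$ and fix all states. This is an involution which preserves $Z$, so it lies in $\Fin$. We have $\varphi_\mu(g_\mu o)=a$, and \eqref{eq;light} is vacuous at $\mu$.

\medskip\noindent\textbf{A proper initial segment $\nu$ of $\mu$.}
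The permutation $\pi=\tilde g_\nu$ is already defined. By \eqref{eq;light} at the children of $\nu$, together with (W2) and (W3), it fixes every $b\in B$ with $w(\nu,b)<w(\mu)$. Similarly, by the choice of $N$:
\begin{itemize}
\item if $(\nu,s)$ is relevant, then $\hat g_\nu$ fixes $s$;
\item if $(\nu,(s,d))$ is relevant, then $\hat g_\nu$ fixes $s$ and all the tags $\ext{s}{d,j}$.
\end{itemize}
Taking $g_\nu=\pi$ would give a valuation, but it might move the flags. So we correct $\pi$ on finitely many states.

By Lemma~\ref{lem;regular}, choose $n\geq l$ such that $\pi B_{n'}=B_{n'}$ for all $n'\geq n$. Call a state $b$ \textbf{active} if $b\in B_n$ and $\pi b\neq b$.

\begin{claim}\label{claim;room}
Let $b$ be active, and let $c$ be either $\varphi_\nu(b)$ or $\varphi_\nu(\pi b)$. There is $r\in(B\setminus B_n)\cup\{\bot\}$ such that $\varphi_\nu(r)=c$ and, for all relevant $(\nu,p)$ and all $i$,
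\[
b\in C^p_i\implies r\in C^p_i\cup\{\bot\}.
\]
\end{claim}
\begin{proof}
If $c=\bot$, take $r=\bot$. Otherwise write $b=(S,m)$, and let $S^\circ$ be the set of tags in $S$ which are fixed by $\hat g_\nu$. It is a proper subset of $S$, closed under initial segments. It is contained in both $S$ and $\hat g_\nu S$, so $c\in D^\varphi_{\nu,s}$ for all $s\in S^\circ$.

\emph{Case 1: $S^\circ$ contains a leaf.} Let $r=(S^\circ,n)$.

\emph{Case 2: $S^\circ$ contains no leaf.} For each relevant $(\nu,(s,d))$ with $s\in S^\circ$, use \eqref{eq;cover} to find $j$ with $c\in D^\varphi_{\nu,\ext{s}{d,j}}$, and add the tag $\ext{s}{d,j}$ to $S^\circ$. Add also a leaf and its initial segments, chosen so that $c$ lies in all the corresponding sets. Call the result $S'$, and let $r=(S',n)$.

In both cases $r$ is a state outside $B_n$ with $\varphi_\nu(r)=c$. Since $b\in B_n$, the implication holds for $p=\infty$.

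Now let $p$ be $s$ or $(s,d)$. The tags $s$ and $\ext{s}{d,j}$ are fixed by $\hat g_\nu$. So if $b$ lies in $B(s)$, $B(\ext{s}{d,j})$ or $B(s,d)$, then $r$ lies in the same set. It remains to consider $b\in B_{k,n'}(s)$. Then $s\in S^\circ$. In Case 1 we have $\#S^\circ<\#S\leq k$, so $r\in B_{k,n'}(s)$. In Case 2 the tag $s$ is not a leaf, so $p=(s,d)$ and $r\in B(s,d)$.
\end{proof}

For each active $b$, let $r_b$ and $r'_b$ be given by the claim for the values $\varphi_\nu(b)$ and $\varphi_\nu(\pi b)$ respectively. Let $\eta$ be the endomorphism of $T$ which sends each active $b$ to $t(b,r_b,r'_b)$ and fixes the other generators. It fixes all the $r_b$ and $r'_b$, so it is an involution, and $\eta\in\Fin$. Let $\pi'$ be the identity on $B_n$ and agree with $\pi$ elsewhere. Define
\[
g_\nu=\eta\pi'.
\]
Then $g_\nu\in\Fin\cdot\pi$. It fixes every generator which $\pi$ fixes, so \eqref{eq;light} holds. We also have
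\begin{equation}\label{eq;values}
\varphi_\nu(g_\nu b)=\varphi_\nu(\pi b)\qquad\textrm{for all }b\in B.
\end{equation}
For active $b$ this follows from the definition of $t$, and otherwise $g_\nu b=\pi b$. This completes the definition of $g\in\Lambda$.

\medskip\noindent\textbf{Proof of (1) and (2).}
We have $\psi_\nu=\varphi_{g\nu}\circ g_\nu$, and $g$ fixes the initial segments of $\mu$ by Remark~\ref{rem;path}. So $\psi_\mu(o)=a$, and $\psi_\nu(o)=\varphi_{g\nu}(o)$ for $\nu\neq\mu$. For every node $\nu$ and state $b$,
\[
\psi_\nu(b)=\varphi_{g\nu}(\tilde g_\nu b).
\]
At the proper initial segments of $\mu$ this is \eqref{eq;values}. At all other nodes, both $g_\nu$ and $\tilde g_\nu$ fix $b$. By \eqref{eq;equivariant}, $D^\psi_{\nu,s}=D^\varphi_{g\nu,\hat g_\nu s}$. The conditions of Definition~\ref{def;valuation} for $\psi$ now follow from those for $\varphi$ and from $a\in D^\varphi_{\mu,\es}$.

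By \eqref{eq;light} and (W2), $g$ fixes every node of weight at most $w(\mu)$. This gives (2).

\medskip\noindent\textbf{Proof of (3).}
For the same reason, $g$ fixes the points in $\Omega'$ and the relevant pairs. Let $(\nu,p,\sigma)\in\Omega'$, with $\sigma=(\rho\gen{C'_i})_i$. We must show that $g_\nu\sigma=\sigma$. Since $w(\nu)<w(\mu)$, either $g_\nu$ is the identity or $g_\nu=\eta\pi'$ as above. Assume the latter. By the choice of $N$, no state in $B_l$ is active.

The permutation $\pi'$ preserves each $C^p_i$, as in the proof of Lemma~\ref{lem;flags}. It fixes $B_l$ pointwise, so it preserves each $C'_i$ too.

If $b\in C'_i$ is active, then $b\notin B_l$, so $b\in C^p_i$. By Claim~\ref{claim;room}, both $r_b$ and $r'_b$ lie in $(C^p_i\setminus B_l)\cup\{\bot\}$, which is contained in $\gen{C'_i}$. So the involution $\eta$ preserves $\gen{C'_i}$, and hence so does $g_\nu$.

Finally, $g_\nu$ fixes $T_l$ pointwise and preserves $\gen{B\setminus B_l}$, while $\rho$ preserves $T_l$ and fixes $\gen{B\setminus B_l}$ pointwise. So the two commute, and $g_\nu\sigma=\sigma$.
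\end{proof}

\begin{thebibliography}{KMPZ22}

\bibitem[All20]{All20} S. Allison, Non-Archimedean TSI Polish groups and their potential Borel complexity spectrum, arXiv:2010.05085.

\bibitem[AP24]{AP24} S. Allison and A. Panagiotopoulos, The class and dynamics of $\alpha$-balanced Polish groups, preprint, 2024.

\bibitem[CC22]{CC22} J. D. Clemens and S. Coskey, New jump operators on equivalence relations, J. Math. Log. 22 (2022), no. 3, 2250015.

\bibitem[Dei77]{Dei77} R. Deissler, Minimal models, J. Symbolic Logic 42 (1977), 254--260.

\bibitem[Fri00]{Fri00} H. Friedman, Borel and Baire reducibility, Fund. Math. 164 (2000), 61--69.

\bibitem[Gao98]{Gao98} S. Gao, On automorphism groups of countable structures, J. Symbolic Logic 63 (1998), 891--896.

\bibitem[Gao09]{Gao09} S. Gao, Invariant descriptive set theory, CRC Press, 2009.

\bibitem[Gre73]{Gre73} J. Gregory, Uncountable models and infinitary elementary extensions, J. Symbolic Logic 38 (1973), 460--470.

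\bibitem[HKL90]{HKL90} L. A. Harrington, A. S. Kechris and A. Louveau, A Glimm--Effros dichotomy for Borel equivalence relations, J. Amer. Math. Soc. 3 (1990), 903--928.

\bibitem[Hjo99]{Hjo99} G. Hjorth, Orbit cardinals: on the effective cardinalities arising as quotient spaces of the form $X/G$ where $G$ acts on a Polish space $X$, Israel J. Math. 111 (1999), 221--261.

\bibitem[Hjo02]{Hjo02} G. Hjorth, A dichotomy theorem for turbulence, J. Symbolic Logic 67 (2002), 1520--1540.

\bibitem[Kano08]{Kano08} V. Kanovei, Borel equivalence relations: structure and classification, Amer. Math. Soc., 2008.

\bibitem[KMPZ22]{KMPZ22} A. S. Kechris, M. Malicki, A. Panagiotopoulos and J. Zielinski, On Polish groups admitting non-essentially countable actions, Ergodic Theory Dynam. Systems 42 (2022); arXiv:1909.08110.

\bibitem[Kei70]{Kei70} H. J. Keisler, Logic with the quantifier ``there exist uncountably many'', Ann. Math. Logic 1 (1970), 1--93.

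\bibitem[LZ20]{LZ20} P. B. Larson and J. Zapletal, Geometric set theory, Amer. Math. Soc., 2020.

\bibitem[LP18]{LP18} M. Lupini and A. Panagiotopoulos, Games orbits play and obstructions to Borel reducibility, Groups Geom. Dyn. 12 (2018), 1461--1483.

\bibitem[Sha19]{Sha19} A. Shani, Strong ergodicity around countable products of countable equivalence relations, arXiv:1910.08188.

\bibitem[Spe61]{Spe61} C. Spector, Inductively defined sets of natural numbers, in Infinitistic Methods, Pergamon, 1961, 97--102.

\bibitem[Zap11]{Zap11} J. Zapletal, Pinned equivalence relations, Math. Res. Lett. 18 (2011).

\end{thebibliography}
\end{document}
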